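# The curvature of the Kähler–Ricci flow on a Fano quadric bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the blow-up rate and the singularity model of the Kähler–Ricci flow on an infinite class of K-unstable Fano manifolds, for every initial Kähler metric in the anticanonical class. If the flow becomes extinct at time $1$, the maximum of the curvature is comparable to $(1-t)^{-1-\gamma}$, where $\gamma>0$ is an explicit transcendental number. At the points of maximal curvature, the rescaled metrics converge to the product of a flat space and the non-flat Calabi–Yau metric on $\mathbb C^k$ of Li, Conlon–Rochon and Székelyhidi. There are examples in every complex dimension $n\ge4$, and $\gamma$ takes arbitrarily large values.

## 1. Introduction

Let $B$ be a Kähler–Einstein Fano manifold of dimension $l\geq1$. Let $L$ be a line bundle with $c_1(B)=\lambda c_1(L)$, $\lambda>1$, and let $f\in H^0(B,L^2)$ have smooth reduced zero divisor. Fix $k\ge3$ and put $q(x)=x_1^2+\dots+x_k^2$. By a *quadric bundle* we mean the closure $M$ of
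$$\{q(x)=f(y)\}\subset L^{\oplus k},\qquad y\in B,$$
in the projective completion of $L^{\oplus k}$. It is a Fano manifold of dimension $n=l+k-1$. Its smooth fibres are quadrics on which $\mathrm{SO}_k$ acts with cohomogeneity one; they are the simplest of the non-standard K-manifolds of [Sp]. Each singular fibre has one node. We write $\Sigma$ for the set of nodes and $E$ for the divisor at infinity.

Put $m=k-2$ and $\beta=m/(m+1)$. We call $M$ *unstable* if
$$\int_0^{m+1}(\mu-m)\,\mu^m(\lambda+m-\mu)^l\,d\mu<0. \tag{1.1}$$
There is then a unique $c>0$ with
$$\int_0^{m+1}(\mu-m)\,\mu^m(\lambda+m-\mu)^l\,e^{c\mu}\,d\mu=0, \tag{1.2}$$
and we set
$$\gamma=\frac{2(k-2)}{k}\,c .$$

The Ricci tensor of K-manifolds was computed in [KS] and [Sp] in order to find non-homogeneous Kähler–Einstein metrics. That existence problem is now solved for all spherical Fano manifolds [De]. Our aim is to describe what the Kähler–Ricci flow does when no canonical metric exists.

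The normalized flow on a Fano manifold converges to a Kähler–Ricci soliton on a possibly singular variety ([CW], [Ba]), and this variety is determined algebraically ([CSW], [HL]). Li, Tian and Zhu [LTZ] found the first examples where it is singular, so that the flow is of Type II; see also [De1]. This does not happen on surfaces ([CCHZ], [XZ]). These results give neither the rate at which the curvature blows up nor the geometry at the curvature scale.

For the Riemannian Ricci flow, Type II rates or models have been obtained for specially constructed initial metrics ([AIK], [Ap], [Sto], [OA]). To our knowledge, neither has been determined for a finite-time Type II singularity of the compact Kähler–Ricci flow.

Let $\mathcal C=\{q=0\}\subset\mathbb C^k$, with its Ricci-flat cone metric $i\partial\bar\partial|x|^{2\beta}$. Two complete Ricci-flat Kähler metrics are associated with it. The first is Stenzel's metric on $\{q=1\}$ [Ste]. The second, which we call the *exotic metric*, lives on $\mathbb C^k$ and has tangent cone $\mathcal C\times\mathbb C$ at infinity ([Li], [CR], [Sz]). By [Sz1], it is the only complete Ricci-flat Kähler metric on $\mathbb C^k$ with this tangent cone, up to scaling and isometry.

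**Theorem 1.1.** *Let $M$ be an unstable quadric bundle, and let $\omega(\tau)$ solve $\partial_\tau\omega=\omega-\mathrm{Ric}(\omega)$ with an arbitrary initial Kähler metric in $2\pi c_1(M)$. Let $\tau_i\to\infty$.*

1. *There is $C$ such that, for all $\tau\geq 0$,*
$$C^{-1}e^{\gamma\tau}\le\max_M|\mathrm{Rm}(\omega(\tau))|\le Ce^{\gamma\tau}.$$
2. *Let $z_i$ be points of $\Sigma$, or points where $|\mathrm{Rm}(\omega(\tau_i))|$ is maximal. A subsequence of $(M,e^{\gamma\tau_i}\omega(\tau_i),z_i)$ converges smoothly to the product of flat $\mathbb C^{l-1}$ and a multiple of the exotic metric on $\mathbb C^k$.*
3. *Let $z\in M\setminus E$ lie in a smooth fibre. A subsequence of $(M,e^{\beta c\tau_i}\omega(\tau_i),z)$ converges smoothly to the product of flat $\mathbb C^l$ and a multiple of Stenzel's metric.*

For the unnormalized flow $(1-t)\,\omega(-\log(1-t))$, part 1 says that $\max|\mathrm{Rm}|$ is comparable to $(1-t)^{-1-\gamma}$. No symmetry of the initial metric is assumed.

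**Corollary 1.2.** *The exponent $\gamma$ is always transcendental. Unstable quadric bundles exist in every dimension $n\geq4$, and their exponents are unbounded as $n\to\infty$. For every $n\ge5$, the exotic metric on $\mathbb C^n$ is itself a singularity model of a compact Kähler–Ricci flow.*

The proof has three steps.

- We show that the Kähler potentials approach those of an explicit singular soliton exponentially fast, with no drift by automorphisms (Theorem 4.1).
- We turn this $C^0$ estimate into a two-sided estimate of the metric at all scales (Theorem 5.1).
- We identify the blow-up limits (§6).

The first two steps rest on one linearization lemma, proved in §3.

The scheme of improving a $C^0$ approximation modulo automorphisms, by means of a non-concentration estimate, is adapted from the elliptic arguments of [Sz1] and [CS], and ultimately from [Sa]. The soliton comes from the Calabi ansatz, as in [Ko]. The exotic metric on $\mathbb C^3$ appeared as a bubble at the nodes of a fibration in [Li1], for collapsing Calabi–Yau metrics.

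*Notation.* We write $A\asymp A'$ if $C^{-1}A\le A'\le CA$. The Laplacian is $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. The group of linear maps preserving $q$ up to a factor is $\mathrm{CO}_k$. We put
$$\rho=|x|^\beta,\qquad D_R(x,y)=(R^{1/\beta}x,Ry).$$
On $L^{\oplus k}$, the norm $|x|$ is taken with the Hermitian metric fixed in §2.2. The sup norm is $\|\cdot\|$.

## 2. Fundamentals of quadric bundles

### 2.1 The family $X_F$ and its symmetries

Let $P$ be the projective completion of $L^{\oplus k}$, with hyperplane at infinity $H$, and identify $B$ with the zero section. For $F\in H^0(B,L^2)$, let $X_F\subset P$ be the closure of $\{q(x)=F(y)\}$. It is singular exactly where $x=0$ and $F=dF=0$. Thus $M=X_f$ is smooth, while $X_0$ is locally $\mathcal C\times\mathbb C^l$ along $B$. By adjunction, $-K_{X_F}$ is the restriction of the ample bundle
$$\mathcal L=(m+1)(H+L)+(\lambda-1)L .$$

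In local coordinates, let $\Omega_F$ be the residue of $dx\wedge dy/(q-F)$ and $|\Omega_F|^2$ the associated volume form. The form $\Omega_F$ has a pole of order $m+1$ at infinity. Its fibrewise volume satisfies
$$\operatorname{vol}\{q(x)=F(y),\ \rho\le R\}\le CR^{2(m+1)} \tag{2.1}$$
uniformly in $F(y)$, since scaling reduces this to the cases $F(y)=0,1$.

We write the flow as
$$\partial_s\varphi=\log\frac{(i\partial\bar\partial\varphi)^n}{|\Omega_F|^2}+\kappa\varphi. \tag{2.2}$$
For $\kappa=1$ this is the normalized flow. Then $\varphi$ is the local weight of a metric on $-K_{X_F}$, the equation is intrinsic, and one may add $be^s$ to a solution. For $\kappa=0$ it is the local form of the unnormalized flow.

Let $G$ be the group of automorphisms of $P$ generated by $\mathrm{CO}_k$ and the lifts to $L$ of the automorphisms of $B$. All automorphisms of $B$ lift, because $\operatorname{Pic}B$ is torsion free. An element $g\in G$ maps $X_F$ to some $X_{gF}$, and $g^*\Omega_{gF}=J_g\Omega_F$ with $J_g$ independent of $F$. Hence $G$ acts on $\mathcal L$ compatibly with the normalized flows on all the $X_F$.

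Every automorphism of $X_0$ that commutes with the dilations of $x$ lies in $G$. Indeed, it preserves $B$ and is homogeneous of degree one on the fibres, hence linear on them. The entries of its matrix are holomorphic functions on $B$, hence constant.

We shall use the central elements
$$e_s(x,y)=(e^{-cs/2}x,y),\qquad e_sF=e^{-cs}F .$$

### 2.2 The two model flows

Let $\Phi(x,y)$ be a local $\mathrm U_k$-invariant function, strictly plurisubharmonic for $x\ne0$. In this paragraph $|x|$ is the Euclidean norm in a trivialization, and $\mu=\partial\Phi/\partial\log|x|^2$. Write $dq=2q\,\partial\log|x|^2+\zeta$. For the metric $i\partial\bar\partial\Phi$, the covector $\zeta$ is orthogonal to $\partial|x|^2$ and to the $dy_j$, and $|\zeta|_\Phi^2=4(|x|^4-|q|^2)/\mu$. On $X_F$, the ratio $(i\partial\bar\partial\Phi)^n/|\Omega_F|^2$ is a constant times $\det(\Phi_{i\bar j})\,|d(q-F)|^2_\Phi$. Therefore
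$$\frac{(i\partial\bar\partial\Phi)^n}{|\Omega_F|^2}=\mathcal M(y,|x|)\left(1-\frac{|F|^2}{|x|^4}+\frac{\mu}{4|x|^4}\big|2F\,\partial\log|x|^2-dF\big|_\Phi^2\right), \tag{2.3}$$
where $\mathcal M=\mathrm{const}\cdot\det(\Phi_{i\bar j})|x|^4/\mu$ is the value of the ratio on $X_0$.

For
$$\varphi_*=|y|^2+\rho^2$$
the function $\mathcal M$ is constant. We normalize $|\Omega_F|^2$ so that it equals $1$.

Fix a metric $e^{-\varphi_L}$ on $L$ whose curvature $\omega_L$ satisfies $\mathrm{Ric}(\omega_L)=\lambda\omega_L$. Write $\omega_L^l=e^{-\varphi_B}|dy|^2$, and let $a=\log|x|^2$, computed with this metric.

**Lemma 2.1.** *There is a continuous metric $\Phi=\Psi(a)+m\varphi_L+\varphi_B$ on $\mathcal L$, smooth and positively curved on $P\setminus B$, such that $\Phi_s=e_s^*\Phi$ solves the normalized flow on $X_0\setminus B$. Near $B$, $\Psi$ is a smooth function of $\rho^2$ with positive derivative.*

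*Proof.* Put
$$p(\mu)=\mu^m(\lambda+m-\mu)^le^{c\mu},\qquad \Theta(\mu)=\frac1{p(\mu)}\int_0^\mu(m-u)p(u)\,du .$$
By (1.2), $\Theta$ is positive on $(0,m+1)$ and vanishes at both ends, with $\Theta'(0)=\beta$ and $\Theta'(m+1)=-1$. Solve $d\mu/da=\Theta(\mu)$ and $\Psi'=\mu$.

Near $a=-\infty$, $\Psi$ is a smooth function of $e^{\beta a}=\rho^2$. Near $a=+\infty$, $\Psi-(m+1)a$ is a smooth function of $e^{-a}$. Both have positive derivative at $0$. Since $\lambda+m-\mu>0$, this gives the regularity and positivity of $\Phi$.

By (2.3), on $X_0$,
$$\frac{(i\partial\bar\partial\Phi)^n}{|\Omega_0|^2}=\mathrm{const}\cdot\mu^m(\lambda+m-\mu)^l\,\Theta\, e^{-ma-m\varphi_L-\varphi_B}.$$
The identity $(p\Theta)'=(m-\mu)p$ gives $p\Theta=\mathrm{const}\cdot e^{ma-\Psi}$. After adding a constant to $\Psi$, the right side of (2.2) is therefore $-c(\mu-m)$. This equals $\partial_s\Phi_s$, because $\Phi_s=\Psi(a-cs)+mcs+m\varphi_L+\varphi_B$. ∎

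Thus $\Phi$ is a Kähler–Ricci soliton on the klt Fano variety $X_0$. We use two *model flows*.

- **Model I** is $\Phi_s$ on $P$, for $s\in[0,T]$, with $\kappa=1$.
- **Model II** is $\Phi_s\equiv\varphi_*$ on $U=\{\rho<1,\ |y|<1\}\subset\mathbb C^k\times\mathbb C^l$, for $s\in(-1,0]$, with $\kappa=0$. Here $F$ is a holomorphic function on $\{|y|<1\}$, and estimates are meant on compact subsets.

In either case, let $\Delta$ be the Laplacian of $i\partial\bar\partial\Phi_s|_{X_F}$. Let $\mathcal E$ be the right side minus the left side of (2.2), evaluated at $\Phi_s|_{X_F}$. Away from $\{x=0\}$ we have $\mathcal E=O(\|F\|)$.

**Lemma 2.2.** *In a neighbourhood of $\{x=0\}$ independent of $F$, the following hold.*

1. *For $x\neq0$, we have $i\partial\bar\partial\Phi_s\asymp i\partial\bar\partial(|y|^2+\rho^2)$, $\ \Delta\rho^2\ge C^{-1}$, and $\ \Delta\rho^{-1}\le-C^{-1}\rho^{-3}$.*
2. *For $x\ne0$, we have $0\le\mathcal E\le C\|F\|^2\rho^{-8}$.*
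3. *If $X_F$ and $\varphi$ are smooth and $b\ge0$, then $\varphi-\Phi_s-b\rho^2$ has no local minimum at a point with $x=0$.*
4. *If $\varphi$ is plurisubharmonic, then on each fibre the maximum of $\varphi-\Phi_s$ over $\{\rho\le R\}$ exceeds its maximum over $\{\rho=R\}$ by at most $CR^2$.*

*Proof.* The model is a smooth function of $(y,\rho^2,s)$. Let $h>0$ be its $\rho^2$-derivative at $\rho=0$. Up to a relative error $O(\rho)$, its complex Hessian is the product of a metric in $y$ and the metric $h\,i\partial\bar\partial\rho^2$ in $x$.

On any complex hyperplane, the trace of $h\,i\partial\bar\partial\rho^2$ is thus at least $k-1-O(\rho)$. Also $h|\partial\rho^2|^2\le(1+O(\rho))\rho^2$. Since $k-1>3/2$, part 1 follows from
$$\Delta\rho^{-1}=\tfrac12\rho^{-3}\big(\tfrac32\rho^{-2}|\partial\rho^2|^2-\Delta\rho^2\big).$$

The error $\mathcal E$ is the logarithm of the bracket in (2.3). We have $\mu|\partial\log|x|^2|_\Phi^2=1/\beta+O(\rho)$, and $\partial|x|^2$ is orthogonal to $dF$ up to an angle $O(\rho)$. As $1/\beta>1$, the bracket is at least $1$. It is at most $1+C\|F\|^2|x|^{-4}$, and $|x|^4\ge\rho^8$. This proves part 2.

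For part 3, restrict to a line of the cone through the point, with coordinate $u$. The function is a smooth function minus $(h'+o(1))|u|^{2\beta}$, with $h'>0$. Since $2\beta<2$, its averages over small circles are less than its value at the centre.

Part 4 follows from the maximum principle for $\varphi$ on the fibre, where $\Phi_s$ varies by $O(R^2)$. ∎

## 3. The linearized flow

### 3.1 Non-concentration at the singular set

We use Savin's small perturbation theorem [Sa] in its parabolic form [Wa]. Together with Schauder estimates, it gives the following. If a smooth solution of (2.2) on a parabolic cylinder in $\mathbb C^n$ is $\delta$-close in $C^0$ to a fixed smooth solution, and $\delta$ is small, then the difference is $O(\delta)$ in every $C^j$ norm on smaller cylinders.

This applies to solutions on $X_F$ away from $\{x=0\}$ when $\|F\|\le\delta$. Indeed, $X_F$ is locally identified there with $X_0$ by a biholomorphism $O(\|F\|)$-close to the identity. In the affine part we can also match $\Omega_F$ with $\Omega_0$: write $q=x'x''+q'$ with $x'\neq0$, and translate $x''$ by $F/x'$.

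**Lemma 3.1.** *Consider either model. Let $\delta_i\to0$ and $\|F_i\|\le\delta_i^5$, with $X_{F_i}$ smooth. Let $\varphi_i$ solve (2.2) on $X_{F_i}$, and suppose that $w_i=(\varphi_i-\Phi_s)/\delta_i$ is uniformly bounded.*

*After the initial time, a subsequence converges smoothly on the regular part of $X_0$ to a bounded solution of $\partial_sv=\Delta v+\kappa v$. If $(z_i,s_i)$ tends to a singular point $(z_0,s_0)$ after the initial time, then every limit value of $w_i(z_i,s_i)$ lies between the lower limit $v_*$ and the upper limit $v^*$ of $v$ at $(z_0,s_0)$.*

*Proof.* The first assertion follows from the small perturbation theorem. For the second, drop the index $i$, let $|w|\le C_0$, and take coordinates centred at $z_0$.

Given $\eta>0$, choose a small $R_1$ such that $v_*-\eta\le v\le v^*+\eta$ when $|y|,|s-s_0|,\rho\le R_1$. Put
$$S=A\big(|y|^2+(s-s_0)^2\big)-A'\rho^2,\qquad A=2C_0/R_1^2 .$$
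By Lemma 2.2(1), we can fix $A'$ so large that $(\partial_s-\Delta)S\geq C_0+1$ on this set. Choose $R_2\le R_1$ with $A'R_2^2\le\eta$. We work on $\{|y|,|s-s_0|\le R_1,\ \rho\le R_2\}$.

*Upper bound.* Concavity of $\log\det$ gives
$$(\partial_s-\Delta-\kappa)(\varphi-\Phi_s)\le\mathcal E. \tag{3.1}$$
On $\{\rho\ge\delta\}$ we have $\mathcal E\le C\delta^2$, so $(\partial_s-\Delta)w\le C_0+C\delta$ there. We claim that on this set
$$w\le v^*+3\eta+S+2C_0\delta/\rho .$$
The right side is at least $C_0$ where $\rho=\delta$, $|y|=R_1$ or $s=s_0-R_1$. It is at least $v^*+2\eta$ where $\rho=R_2$, and $w$ converges smoothly there. Since $\Delta\rho^{-1}\le0$, the maximum principle proves the claim for large $i$.

On $\{\rho\ge\delta^{3/4}\}$ the last term tends to zero. By Lemma 2.2(4), the resulting bound extends to $\{\rho\le\delta^{3/4}\}$ with an error $O(\delta^{1/2})$. Hence $\limsup w_i(z_i,s_i)\le v^*+3\eta$.

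*Lower bound.* On the parabolic boundary of the whole region, $w+S\ge v_*-3\eta$ for large $i$. Suppose that $w+S$ has a smaller minimum elsewhere. By Lemma 2.2(3), $x\ne0$ at that point. There
$$i\partial\bar\partial\varphi\ge i\partial\bar\partial(\Phi_s-\delta S),\qquad \partial_sw\le-\partial_sS .$$
The form $i\partial\bar\partial S$ is bounded with respect to $i\partial\bar\partial\Phi_s$, and $\mathcal E\ge0$. So (2.2) gives $\partial_sw\ge-\Delta S-C_0-O(\delta)$, contrary to the choice of $A'$. Hence $\liminf w_i(z_i,s_i)\geq v_*-3\eta$. ∎

In particular, suppose $Q$ is continuous on the ambient space and $|v-Q|\le\eta$ at the regular points near a compact set. Then $|w_i-Q|\le\eta+o(1)$ on that set, including near the singular points.

### 3.2 Solutions of the linear equation

Both model spaces are locally bi-Lipschitz to $\mathcal C\times\mathbb C^l$, so the Sobolev inequality and Rellich's theorem hold on them. The singular set has real codimension $2(m+1)\ge4$, hence zero capacity. Bounded solutions on the regular part are therefore weak solutions, and the usual energy estimates and Moser's sup estimate apply.

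For $Z\in\operatorname{Lie}(\mathrm{CO}_k\times\mathrm{GL}_l)$, put $Q_Z=\frac{d}{du}\big|_{0}\,\varphi_*\circ\exp(uZ)$. On $X_0$, the function $\Delta Q_Z$ is the constant $\frac d{du}\big|_0\log|J_{\exp uZ}|^2$.

**Lemma 3.2.** *There are $\alpha,C_1>0$ with the following property. Let $v$ solve the linear equation of Model II, with $|v|\le1$. Then there are a pluriharmonic polynomial $p$ and an element $Z$ with $|Z|\le C_1$ such that, for $R\le\frac12$,*
$$|v-p-Q_Z-s\,\Delta Q_Z|\le C_1R^{2+\alpha}\quad\text{on }\{\rho,|y|\le R,\ -R^2\le s\le0\}.$$

*Proof.* We use [HS, Theorem 2.14]. A nonconstant homogeneous harmonic function on $\mathcal C$ of degree in $[0,2]$ has degree greater than $1$. It is the sum of a pluriharmonic function and a function of degree $2$ whose gradient is holomorphic and commutes with dilations. In our case the former is the real part of a linear function of $x$, and the latter is some $Q_Z$. Choose $\alpha\in(0,1)$ such that no harmonic degree lies in $(0,1+\alpha]\cup(2,2+\alpha]$.

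Apply the energy and sup estimates to difference quotients. This bounds all derivatives of $v$ in $(y,s)$ on smaller cylinders. Each such derivative $w$ satisfies $\Delta_{\mathcal C}w=(\partial_s-\Delta_y)w=O(1)$. Separation of variables on $\mathcal C$ gives $w=w|_{x=0}+O(\rho^{1+\alpha})$.

In particular, $\Delta_{\mathcal C}v(\cdot,0,0)$ is a constant plus $O(\rho)$. Separating variables again, $v(\cdot,0,0)$ is a multiple of $\rho^2$, plus harmonic functions of degree at most $2$, plus $O(\rho^{2+\alpha})$.

Now expand $v$ in $(y,s)$ to parabolic order two. The Hermitian forms in $y$ and the function $\rho^2$ are of the form $Q_Z$. The coefficient of $s$ is determined by the equation at the origin. ∎

For $Z\in\operatorname{Lie}G$, put $W_Z=\frac d{du}\big|_0\exp(uZ)^*\Phi$. By Lemma 2.1, $W_Z$ is continuous on $P$ and $\exp(uZ)^*\Phi=\Phi+uW_Z+O(u^2)$ uniformly.

**Lemma 3.3.** *There are $\alpha',C_2>0$, independent of $T$, with the following property. Let $v$ solve the linear equation of Model I, with $|v|\le2e^s$. Then there are $b\in\mathbb R$ and $Z\in\operatorname{Lie}G$ with $|Z|\le C_2$ such that*
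$$|v-be^s-W_Z\circ e_s|\le C_2e^{-\alpha's}\qquad(2\le s\le T).$$

*Proof.* The function $v\circ e_s^{-1}$ solves $\partial_s=\mathcal A+1$. Here $\mathcal A$ is the real drift Laplacian of the soliton for the measure $e^{-\Phi}|\Omega_0|^2$. It has discrete spectrum and bounded eigenfunctions. By spectral decomposition and the sup estimate, it suffices to prove two facts: the nonzero eigenvalues of $-\mathcal A$ are at least $1$, and the real eigenfunctions with eigenvalue $1$ are of the form $W_Z$.

The weighted $\bar\partial$-Laplacian differs from $-\mathcal A$ by a nonzero imaginary multiple of the generator of the circle action on $x$. Decompose a complexified eigenspace, with eigenvalue $\Lambda>0$, under this action. A weight vector $u$ and its conjugate are then eigenfunctions of the $\bar\partial$-Laplacian, with eigenvalues $\Lambda\pm\Lambda'$. Here $\Lambda'$ is proportional to the weight.

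For a cutoff function $\chi$ supported in the regular part, the Bochner formula on a soliton gives
$$(\Lambda+\Lambda'-1)\int\chi^2|\bar\partial u|^2\ge\frac12\int\chi^2|\bar\nabla\bar\partial u|^2-2\int|\bar\partial\chi|^2|\bar\partial u|^2 .$$
Interior estimates give $|\nabla u|\le C/\rho$. Since the codimension is at least $4$, the last term tends to zero for logarithmic cutoffs. Moreover $\bar\partial u\neq0$, because bounded holomorphic functions on $X_0\setminus B$ are constant. The same applies to $\bar u$, so $\Lambda\ge1+|\Lambda'|$.

If $\Lambda=1$, every real eigenfunction $u$ is circle invariant and has holomorphic gradient. This field extends to the normal variety $X_0$, and belongs to $\operatorname{Lie}G$ by §2.1. Its weighted divergence is proportional to $\mathcal Au=-u$. Hence $u=W_Z$ for a multiple $Z$ of it. ∎

## 4. The convergence of the potentials

Let $\varphi(\tau)$ be the potential of the flow in Theorem 1.1.

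**Theorem 4.1.** *There are $g\in G$ and $C,\alpha''>0$ such that*
$$\operatorname{osc}_{X_{gf}}\big(g_*\varphi(\tau)-\Phi_\tau\big)\le Ce^{-\alpha''\tau}.$$

For $g\in G$, put
$$\delta(g,\tau)=\max\Big\{\|gf\|^{1/5},\ \operatorname{osc}_{X_{gf}}\big(g_*\varphi(\tau)-\Phi\big)\Big\}.$$
The proof needs three lemmas. The first uses the following known results, in which $\nu$ is sufficiently divisible.

**(a)** ([CW], [Ba], [WZ].) Along a sequence $\tau_i\to\infty$, the anticanonically polarized manifolds $(M,\omega(\tau_i))$ converge in the Gromov–Hausdorff sense to a soliton on a klt Fano variety $X_\infty$. The embeddings by suitable $L^2$-orthonormal bases of $H^0(M,-\nu K_M)$, and the Bergman densities, converge uniformly to those of $X_\infty$. The limiting embedding is a homeomorphism onto its image, and the images converge in the Hilbert scheme.

**(b)** ([CSW, §§2–3].) The exponential growth rates of the $L^2$ norms define a filtration of $H^0(M,-\nu K_M)$. Under the convergence in (a), the summands of a fixed splitting of this filtration converge to the weight spaces of the soliton field. The choice of splitting is immaterial, since two splittings differ by terms of slower growth.

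**(c)** ([HL], [BW].) Suppose that a special $\mathbb R$-test configuration of $M$ has a central fibre carrying a soliton, whose soliton field is the induced field. Then its filtration is the one in (b), up to a shift, and $X_\infty$ is isomorphic to this central fibre with its soliton.

**Lemma 4.2.** *There are $\tau_i\to\infty$ and $g_i\in G$ with $\delta(g_i,\tau_i)\to0$.*

*Proof.* By Lemma 2.1, (c) applies to the degeneration $e_s(X_f)\to X_0$.

Let $W=\bigoplus W_j\subset H^0(P,\nu\mathcal L)$, where $W_j$ consists of the sections that are $q$-harmonic polynomials of degree $j$ in $x$. This space is $G$-invariant and restricts isomorphically onto $H^0(X_F,-\nu K_{X_F})$ for every $F$. Its grading splits the filtration of the degeneration. The associated map $\iota$ to $\mathbb P(W^*)$ embeds each $X_F$. It also embeds $L^{\oplus k}$, because $W$ contains all sections of degree $0$ and $1$.

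By (a)–(c), the orthonormal embeddings at the times $\tau_i$ can be written as $N_iC_i\circ\iota$. Here $N_i\to1$, each $C_i$ preserves the grading, and $C_i\iota(X_f)\to\iota(X_0)$ in the Hilbert scheme.

The Plücker vector of $\iota(X_0)$ is a weight component of that of $\iota(X_f)$. Projecting to this weight space gives $C_i\iota(X_0)\to\iota(X_0)$. An orbit map of an algebraic group is open onto its image. By §2.1, the graded projective maps fixing $\iota(X_0)$ come from $G$. So, after changing the sequence $N_i\to1$, we may assume that $C_i=g_i\in G$.

Now $\iota(X_{g_if})\to\iota(X_0)$. Thus every point of $X_0\cap L^{\oplus k}$ is a limit of points of $X_{g_if}$. Since $H^0(B,L^2)$ is finite dimensional, $g_if\to0$.

Finally, up to a constant, $g_{i*}\varphi(\tau_i)=\nu^{-1}(\log|N_i\iota|^2-\log\varrho_i)$, where $\varrho_i$ is the Bergman density. The analogous formula holds for $\Phi$ on $X_0$. By (a) and the continuity of $\Phi$, the oscillation of the difference tends to zero. ∎

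**Lemma 4.3.** *Fix $T$. Let $\varphi$ solve the normalized flow on a smooth $X_F$, with $\|F\|\le\delta^5$ and $|\varphi(0)-\Phi|\le\delta$. If $\delta$ is small enough, then $|\varphi(s)-\Phi_s|\le2e^s\delta$ on $[0,T]$.*

*Proof.* Put $\psi=\varphi-\Phi_s$. Constants may depend on $T$. By Lemma 2.2, $\mathcal E\ge-C\delta^5$, and the minimum of $\psi$ is never attained at $x=0$. The minimum principle gives $\psi\ge-e^s(\delta+C\delta^5)$.

Let $K=\sup\max(\psi,0)$. Let $b$ be a positive smooth function on $P\setminus B$, equal to $1/\rho$ near $B$. By Lemma 2.2(1), $\Delta b+b\le C$. Apply (3.1) and the maximum principle to $\psi-K\delta b$ on $\{\rho\ge\delta\}$. This gives
$$\psi\le K\delta b+e^s(\delta+C\delta^2+CK\delta).$$
Use this bound on $\{\rho\ge\delta^{3/4}\}$, and Lemma 2.2(4) on the complement. We obtain $\psi\le e^s\delta+C\delta^{3/2}+CK\delta^{1/4}$ everywhere. Hence $K\le C\delta$, and the upper bound follows. ∎

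**Lemma 4.4.** *There are $T,\bar\delta,C>0$ with the following property. If $\delta(g,\tau)\le\delta\le\bar\delta$, then some $u\in G$ with $\operatorname{dist}(u,1)\le C\delta$ satisfies $\delta(ue_Tg,\tau+T)\le\delta/2$.*

*Proof.* Choose $T\ge3$ with $C_2e^{-\alpha'(T-1)}\le1/8$ and $e^{-cT}\le2^{-6}$. Choose $C$ so that $\operatorname{dist}(\exp\delta Z,1)\le C\delta$ when $|Z|\le C_2$ and $\delta$ is small.

Suppose the assertion fails for a sequence $(g_i,\tau_i,\delta_i)$ with $\delta_i\to0$. Consider the flows $g_{i*}\varphi(\tau_i+s)$, with the additive constants chosen so that Lemma 4.3 applies. Lemmas 3.1 and 3.3 give $Z$ such that, along a subsequence,
$$\operatorname{osc}\big((e_Tg_i)_*\varphi(\tau_i+T)-\Phi-\delta_iW_Z\big)\le\big(\tfrac14+o(1)\big)\delta_i .$$
Take $u_i=\exp(\delta_iZ)$. Then $u_i^*\Phi=\Phi+\delta_iW_Z+O(\delta_i^2)$, and $\|u_ie_Tg_if\|\le2e^{-cT}\delta_i^5\le(\delta_i/2)^5$. So the assertion holds for large $i$, a contradiction. ∎

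*Proof of Theorem 4.1.* By Lemma 4.2, choose $g_0,\tau_0$ with $\delta(g_0,\tau_0)\le\bar\delta$, and iterate Lemma 4.4. The corrections $u_j$ are $O(2^{-j})$-close to the identity. Hence $u_j\cdots u_0g_0$ converges at this rate to some $g'\in G$.

Since $e_s$ is central, $g=e_{-\tau_0}g'$ satisfies $\delta(e_\tau g,\tau)\le C2^{-j}$ at $\tau=\tau_0+jT$. Lemma 4.3 covers the intermediate times. ∎

From now on we identify $M$ with $X_{gf}$ and rename $gf$ as $f$.

## 5. The metric near the singular set

Fix a large time $\tau$. Use $e_\tau$ to identify $M$ with $X_{\varepsilon f}$, where $\varepsilon=e^{-c\tau}$. Define
$$d=\varepsilon^{m/(m+2)},\qquad \sigma(y)=d+|\varepsilon f(y)|^{\beta/2},\qquad r=\rho+\sigma(y).$$
Then $d^{2/\beta}=\varepsilon d$ and $d^{-2}=e^{\gamma\tau}$.

**Theorem 5.1.** *There is a neighbourhood of $B$ in $P$ on which, uniformly for large $\tau$ and in a fixed finite atlas,*
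$$\omega(\tau)\asymp i\sum dy_j\wedge d\bar y_j+r^{2-2/\beta}\,i\sum dx_j\wedge d\bar x_j,\qquad |\mathrm{Rm}|\le Cr^{-2}. \tag{5.1}$$
*After rescaling by $D_{r(z)}$ about the base point of $z$, all derivatives of $r(z)^{-2}\omega(\tau)$ are uniformly bounded near $z$. Outside the neighbourhood, the curvature is uniformly bounded.*

We need two lemmas. We shall use Perelman's estimates [ST]: along the flow, the oscillation and the gradient of the Ricci potential are bounded, and balls of radius $R\le1$ have volume at least $C^{-1}R^{2n}$. We also use [SW]: a Kähler–Ricci flow uniformly equivalent to the Euclidean metric on a parabolic cylinder has bounded derivatives of all orders on smaller cylinders.

By Theorem 4.1 and Lemma 4.3, we may choose the additive constant so that
$$\varphi(\tau+s)-\Phi_s\to0\quad\text{uniformly on }X_{\varepsilon f}\times[-1,0],\quad\text{as }\tau\to\infty. \tag{5.2}$$
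Fix a smooth metric $\Phi_P$ on $\mathcal L$ with positive curvature $\omega_P$.

**Lemma 5.2.** *For $s\in[-\frac12,0]$, the metric $\omega=\omega(\tau+s)$ satisfies $\omega^n\asymp e^{-\Phi_P}|\Omega_{\varepsilon f}|^2$ and $\omega\ge C^{-1}\omega_P$.*

*Proof.* We have $\omega^n=e^{\partial_s\varphi-\varphi}|\Omega_{\varepsilon f}|^2$. By (2.1) and (5.2), $\int e^{-\varphi}|\Omega_{\varepsilon f}|^2\asymp1$. Since $\partial_s\varphi$ is a Ricci potential, Perelman's estimate gives $|\partial_s\varphi|\le C$ on $[-1,0]$. This proves the first assertion.

Put $u=\operatorname{tr}_\omega\omega_P$. The parabolic Schwarz lemma gives $(\partial_s-\Delta_\omega)\log u\le Cu$, while $(\partial_s-\Delta_\omega)(\varphi-\Phi_P)\ge u-C$. For large $A$, the maximum principle bounds $(s+1)\log u-A(\varphi-\Phi_P)$ from above. ∎

In the setting of Model II, call a pair $(F,\varphi)$ *$\delta$-flat* if $X_F$ is smooth, $\varphi$ solves (2.2) on $(X_F\cap U)\times(-1,0]$, and
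$$\|F\|\le\delta^5,\qquad|\varphi-\varphi_*|\le\delta .$$

**Lemma 5.3.** *There are $\theta\in(0,\frac14)$ and $\bar\delta,C>0$ with the following property. If $(F,\varphi)$ is $\delta$-flat with $\delta\le\bar\delta$, then there are a pluriharmonic polynomial $p$ and $A\in\mathrm{CO}_k\times\mathrm{GL}_l$, with $|A-1|\le C\delta$, such that*
$$\varphi'(z,s)=\theta^{-2}(\varphi-p)(AD_\theta z,\theta^2s)+s\log|J_A|^2$$
*solves (2.2) on $X_{F'}=(AD_\theta)^{-1}X_F$, and $|\varphi'-\varphi_*|\le\delta/2$ on the unit cylinder.*

*Proof.* The equation is preserved because $D_\theta$ multiplies $|\Omega|^2$ by $\theta^{2n}$.Choose $\theta\le\frac16$ with $C_1(3\theta)^{2+\alpha}\le\theta^2/4$. Suppose the lemma fails along a sequence $\delta_i\to0$. By Lemmas 3.1 and 3.2, along a subsequence and on the cylinder of size $2\theta$,
$$|\varphi_i-\varphi_*-\delta_i(p+Q_Z+s\Delta Q_Z)|\le\big(\tfrac14+o(1)\big)\theta^2\delta_i .$$
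For $A_i=\exp(-\delta_iZ)$ we have $\varphi_*\circ A_i^{-1}=\varphi_*+\delta_iQ_Z+O(\delta_i^2)$ and $\log|J_{A_i}|^2=-\delta_i\Delta Q_Z$. So $A_i$ and $\delta_ip$ have the required properties for large $i$, a contradiction. ∎

*Proof of Theorem 5.1.* Outside any fixed neighbourhood of $B$, Lemma 5.2 gives $\omega\asymp\omega_P$, and [SW] bounds the curvature.

*Step 1: the initial scale.* Fix $y_0\in B$ and pass to the unnormalized flow through $\omega(\tau)$. Its local potential is $(1-s)\varphi(\tau-\log(1-s))$ plus a function of $s$.

The corresponding potential of the soliton is a smooth function of $(y,\rho^2,s)$. Make a linear change of coordinates centred at $y_0$ and subtract a pluriharmonic polynomial, correcting by the Jacobian as in Lemma 5.3. By Taylor's formula, this potential becomes $\varphi_*+O(R^3)$ on the cylinder of size $R$. The coefficient of $s$ vanishes because of the equation. All these choices are uniformly bounded in $y_0$.

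Let $\delta_0\le\bar\delta$ be a small constant, specified below. By (5.2), there is $r_0>0$ such that rescaling by $r_0$ gives a $\delta_0$-flat pair $(F_0,\varphi_0)$, for all $y_0$ and all large $\tau$.

*Step 2: iteration.* Apply Lemma 5.3 repeatedly, obtaining pairs $(F_j,\varphi_j)$ at the scales $r_j=\theta^jr_0$. Put
$$\eta_j=\|F_j\|^{1/5},\qquad\delta_{j+1}=\max(\delta_j/2,\eta_{j+1}).$$
The $j$-th pair is $\delta_j$-flat. Stop at the first $J$ with $\eta_{J+1}>\delta_0$.

Since $f$ and $df$ have no common zero,
$$\eta_j^5\asymp r_j^{-2/\beta}\varepsilon\big(|f(y_0)|+r_j\big) \tag{5.3}$$
as long as the product of the maps $A$ stays within $\frac12$ of the identity. The constants do not depend on $\delta_0$. As $2/\beta>2$, it follows that $\eta_i\le C(r_j/r_i)^{1/5}\eta_j$ for $i\le j$. Therefore
$$\delta_j\le2^{-j}\delta_0+C\eta_j,\qquad\sum_{i\le j}\delta_i\le C\delta_0\qquad(j\le J). \tag{5.4}$$
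For small $\delta_0$, induction shows that the product of the maps $A$ does stay within $\frac12$ of the identity. Thus (5.3) and (5.4) hold throughout. In particular, $J$ is finite and $r_J\asymp\sigma(y_0)$.

*Step 3: metric estimates.* If $\delta_0$ is small enough, the small perturbation theorem bounds each rescaled metric, its inverse and its derivatives on
$$\{\theta/4\le\rho\le3/4,\ |y|\le3/4\}\times[-3/4,0].$$
This proves the theorem at the points over $y_0$ near $B$, except those with $\rho\le\frac12$ in the $J$-th coordinates.

Work now in these coordinates, with the rescaled metric. By Lemma 5.2, $|\partial y|\le C$ and $\omega^n\asymp|\Omega_{F_J}|^2$. Put $u=\sum|\partial x_j|^2$. Along the unnormalized flow,
$$(\partial_s-\Delta_\omega)u=-\sum|\nabla\partial x_j|^2,\qquad(\partial_s-\Delta_\omega)|x|^2=-u .$$
Let $\chi(y,s)$ be a cutoff function, equal to $1$ for $|y|,|s|\le\frac12$ and supported in $\{|y|,|s|<\frac34\}$. Its gradient and Laplacian are bounded, because $|\partial y|\le C$. Hence $(\partial_s-\Delta_\omega)(\chi^2u)\le Cu$, and $\chi^2u+C|x|^2$ is a subsolution of the heat equation.

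This function is bounded on $\{\rho=3/4\}$, so it is bounded inside. Thus $\omega$ dominates a fixed multiple of the Euclidean metric where $\chi=1$.

Since $|f|+|df|\asymp1$ and $r_J\asymp\sigma(y_0)$, we have $|F_J|+|dF_J|\asymp1$ on this region. On $X_{F_J}$ we also have $|dq|^2\ge4|F_J|$ in the Euclidean norm. So $|d(q-F_J)|\asymp1$. The hypersurface is therefore uniformly smooth, and $|\Omega_{F_J}|^2$ is comparable to its Euclidean volume form.

The volume bound now gives the upper bound for $\omega$, and [SW] bounds its derivatives. Undoing the rescaling proves (5.1). ∎

## 6. The blow-up limits

### 6.1 Proof of Theorem 1.1

**Proposition 6.1.** *Let $\tau_i\to\infty$, and let $z_i$ be points over $y_i\in B$ with $\rho(z_i)\le C\sigma_i$, where $\sigma_i=\sigma(y_i)$. A subsequence of $(M,\sigma_i^{-2}\omega(\tau_i),z_i)$ converges smoothly. Up to scaling, the limit is*

1. *the exotic $\mathbb C^k$ times flat $\mathbb C^{l-1}$, if $\sigma_i/d_i$ is bounded;*
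2. *Stenzel's manifold times flat $\mathbb C^l$, if $\sigma_i/d_i\to\infty$.*

*Proof. Step 1: the limit.* Run the iteration of §5 at $y_i$. Then $J\to\infty$. Take the coordinates of step $\lfloor J/2\rfloor$, dilate them by $D$ to the scale $r_J$, and multiply the metric by $r_J^{-2}$.

The rescaled function $F$ has first derivatives comparable to $(d_i/\sigma_i)^{2/\beta-1}|df|$, and its second derivatives tend to zero. So a subsequence converges to an affine function $\ell(y)$, which is not identically zero by (5.3). It is nonconstant in case 1 and constant in case 2. After a unitary change, $\ell$ depends at most on $y_1$.

By Theorem 5.1, the metrics subconverge smoothly to a Kähler metric $\omega_\infty$ on
$$N=\{q(x)=\ell(y)\}\subset\mathbb C^k\times\mathbb C^l.$$
It satisfies (5.1) with a positive weight $r\le C(1+\rho+|y|)$. Consequently the proper function $(1+|x|^2+|y|^{2/\beta})^{\beta/2}$ is Lipschitz. Thus $N$ is complete, it is the pointed limit, and its balls satisfy
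$$B(R)\subset\{\rho,|y|\le CR\}\qquad(R\ge1). \tag{6.1}$$
By Perelman's gradient estimate, $\omega_\infty^n$ is a constant multiple of $|\Omega_\ell|^2$, so $N$ is Ricci-flat. By non-collapsing, all balls of radius $R$ have volume at least $C^{-1}R^{2n}$.

Let $J/2\le j\le J$. By (5.3) and (5.4), both $\delta_j$ and the linear correction accumulated since step $\lfloor J/2\rfloor$ are $O(2^{-J/2}+(r_J/r_j)^{1/5})$. The small perturbation theorem therefore gives
$$R^{-2}D_R^*\omega_\infty=i\partial\bar\partial\varphi_*+O(R^{-1/5})\qquad(R\to\infty), \tag{6.2}$$
with all derivatives, on compact subsets of $\{x\ne0\}$. In particular, $\omega_\infty^n=|\Omega_\ell|^2$.

*Step 2: splitting.* The functions $|\partial y_j|^2$ are bounded by (5.1) and subharmonic by the Bochner formula. The same holds for $|V_j|^2$, where $V_j=\partial/\partial y_j$, whenever $\ell$ does not depend on $y_j$.

On a complete manifold with nonnegative Ricci curvature, the averages of a bounded subharmonic function over large balls tend to its supremum [LP]. By (2.1) and (6.1), the set $\{\rho\le\eta R\}$ occupies a fraction $O(\eta^{2(m+1)})$ of $B(R)$. Together with (6.2), this shows that all these suprema equal $1$.

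But $1=|V_j(y_j)|\le|V_j|\,|\partial y_j|$. Hence both norms are identically $1$, and $V_j$ is the gradient of $\bar y_j$. It is parallel by the Bochner formula. So $N$ splits isometrically as $N'\times\mathbb C^{l-1}$ in case 1, and as $N'\times\mathbb C^l$ in case 2.

*Step 3: case 2.* Here $N'$ is a smooth affine quadric. Its Kähler form is exact, being a limit of exact forms. It has the same volume form as the Stenzel metric asymptotic to $i\partial\bar\partial\rho^2$. By (6.2), their difference decays at a polynomial rate, with derivatives. The uniqueness theorem for asymptotically conical Calabi–Yau metrics [CH, Theorem 3.1] shows that they coincide.

*Step 4: case 1.* Here $N'=\{q(x)=\ell(y_1)\}$ is biholomorphic to $\mathbb C^k$. Let $Y$ be a tangent cone of $N'$ at infinity. By (5.1), the maps $D_R^{-1}$ are uniformly Lipschitz on bounded subsets of $(N',R^{-2}\omega_\infty)$. They subconverge to a map $\pi:Y\to\mathcal C\times\mathbb C$.

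By (6.2), $\pi$ is a bijective local isometry over the regular part. The preimage of the regular part is dense. Indeed, by (2.1) and non-collapsing, a sufficiently thin tube $\{\rho\le\eta R\}$ contains no ball of a given radius $\eta'R$. Distances in $\mathcal C\times\mathbb C$ can be computed by curves in the regular part, so $\pi$ does not decrease distances.

Conversely, take a curve in $Y$. Replace the part of its image between the first and last singular points by a segment in $\{0\}\times\mathbb C$. Since $|\partial y_1|\le1$, the resulting curve is no longer than the original one. So $\pi$ is an isometry. By [Sz1], $N'$ carries a multiple of the exotic metric. ∎

*Proof of Theorem 1.1.* Since $r\ge d$ and $d^{-2}=e^{\gamma\tau}$, Theorem 5.1 gives the upper bound in part 1.

On $\Sigma$ we have $\rho=0$ and $\sigma=d$. Proposition 6.1 thus proves part 2 for $z_i\in\Sigma$. The limit is not flat, and $\tau_i$ is an arbitrary sequence. This gives the lower bound in part 1.

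By this lower bound and (5.1), the points of maximal curvature satisfy $r\le Cd$. Proposition 6.1 applies to them as well.

Finally, a fixed point $z$ as in part 3 has $\rho\asymp\sigma\asymp\varepsilon^{\beta/2}$ after the identification by $e_\tau$. Since $\varepsilon^{\beta/2}/d\to\infty$, case 2 of the proposition applies. ∎

### 6.2 Examples

*Proof of Corollary 1.2.* Let $p_0$ be the polynomial integrand of (1.1). It has rational coefficients and no negative zero. By (1.2),
$$\int_{-\infty}^{m+1}p_0\,e^{c\mu}d\mu=\int_{-\infty}^0p_0\,e^{c\mu}d\mu\neq0 .$$
The two sides have the form $e^{(m+1)c}R_1(c)$ and $R_0(c)$, where $R_0,R_1$ are rational functions over $\mathbb Q$. By Lindemann's theorem, $c$ is transcendental, and so is $\gamma$.

Take $k=3$, $B=\mathbb P^l$ and $L=\mathcal O(l)$, so that $n=l+2$ and $\lambda=1+1/l$. For $l=2$, the integral (1.1) equals $-1/10$. For $l\ge2$, the ratio
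$$(2+1/l-\mu)^l/(5/2-\mu)^2$$
is nonincreasing on $[0,2]$. Since $\mu-1$ changes sign once, from negative to positive, (1.1) holds for all $l\geq2$.

For fixed $c$, the normalized measure $\mu(2+1/l-\mu)^le^{c\mu}d\mu$ on $[0,2]$ concentrates at $0$ as $l\to\infty$. Hence the solution of (1.2) tends to infinity.

Finally, take $B=\mathbb P^1$, $L=\mathcal O(1)$ and $k=n$. The integral (1.1) equals
$$(n-1)^{n-2}\Big(1-\frac{2(n-1)^2}{n(n+1)}\Big),$$
which is negative for $n\ge5$. Since $l=1$, the limit in Theorem 1.1(2) has no flat factor. ∎

*Remark.* For $B=\mathbb P^l$ and $L=\mathcal O(1)$, the manifold $M$ is the blow-up of the quadric $Q^n$ along a linear subquadric $Q^{k-2}$. These blow-ups were studied by Delcroix [De1]. The arXiv version of that paper lists the case $l=1$ among the Kähler–Einstein ones. Its instability can be checked independently of (1.1): for $n=5$, one finds $(-K_M)^5=4608$ and $\int_0^4(-K_M-sE)^5\,ds=\frac{28}{27}\cdot4608$, so $E$ destabilizes $M$.
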